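\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\bR{\mathbb{R}}\def\bC{\mathbb{C}}\def\bZ{\mathbb{Z}}\def\bQ{\mathbb{Q}}
\def\cF{\mathcal{F}}\def\cO{\mathcal{O}}\def\cV{\mathcal{V}}\def\cE{\mathcal{E}}
\def\cC{\mathcal{C}}\def\cH{\mathcal{H}}\def\cG{\mathcal{G}}\def\cB{\mathcal{B}}
\def\cZ{\mathcal{Z}}\def\cD{\mathcal{D}}\def\cJ{\mathcal{J}}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The uncertainty principle for singular symbols]{The Fefferman-Phong uncertainty principle for singular symbols and periodic zeros of entire functions}
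\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to multiplicative constants, the bottom of the spectrum, the bottom of the essential spectrum and the eigenvalue counting function of anti-Wick operators in $\bR^d$ whose symbol is a nonnegative measure. The admissible symbols include all doubling measures and all measures, however singular, that are periodic with respect to a lattice satisfying an explicit irrationality condition. The formula is of Molchanov-Maz'ya-Shubin type: before averaging the symbol, one discards as many points per period as there are whole Planck cells in a period.

The main step is a sharp bound for the number of common zeros, with multiplicity, of the lattice translates of an entire function of order two in $\bC^d$. It is obtained from a Fredholm resolution that turns the question into one about coherent sheaves on a compact torus. It follows that the density theorems of Lyubarskii and Seip hold, in every dimension, for every finite union of cosets of such a lattice.
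\end{abstract}
\maketitle

\section{Introduction and discussion of the main results}
We study two connected problems. The first is to find the order of magnitude of the spectrum of an anti-Wick operator whose symbol is too singular to be replaced by its averages. The second is to find how many periodic zeros an entire function of several variables can have.

\subsection{The uncertainty principle for singular symbols}
We normalize Planck's constant to $h=1/2\pi$, so that a Planck cell has volume $1$, and we identify $(x,\omega)\in\bR^{2d}$ with $z=x-i\omega\in\bC^d$. Let
\[
\varphi_z(y)=2^{d/4}e^{2\pi i\omega y}e^{-\pi|y-x|^2},\qquad y\in\bR^d,
\]
be the coherent states. If $a\geq0$ is a Radon measure on $\bC^d$ with at most exponential growth, the quadratic form
\[
Q_a(f)=\int_{\bC^d}|\langle f,\varphi_z\rangle|^2\,da(z),\qquad f\in L^2(\bR^d),
\]
is closed on its maximal domain by Fatou's lemma, and is finite on the span of the coherent states. The associated self-adjoint operator $A_a$ is Berezin's anti-Wick operator with symbol $a$ \cite{berezin}.

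Nicola \cite{nicola} proved that, when $a$ is a Muckenhoupt $A_\infty$ weight,
\begin{equation}\label{eq nicola}
\inf\sigma(A_a)\asymp\inf_w a(B(w,1)),\qquad \inf\sigma_{\rm ess}(A_a)\asymp\liminf_{w\to\infty}a(B(w,1)).
\end{equation}
This is the anti-Wick counterpart of a theorem of Fefferman and Phong \cite{fefferman,fp}. He proposed to treat higher eigenvalues, and to reach rougher symbols through a notion of capacity, as Molchanov \cite{molchanov} and Maz'ya and Shubin \cite{mazya} did for Schr\"odinger operators. In their criteria the potential is integrated over a cube from which the most unfavorable \emph{negligible} set has been removed.

Some such correction is needed already for periodic symbols. If $a$ is the counting measure of a sparse lattice, then $A_a$ has a kernel, although the averages of $a$ over a period are positive. For $d\geq2$ this happens even for some arbitrarily dense lattices, so the arithmetic of the periods must also play a role.

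Throughout, $\Lambda\subset\bC^d$ is a lattice of rank $2d$, $X=\bC^d/\Lambda$, and
\[
\nu=\text{volume of }X,\qquad n=\lfloor\nu\rfloor .
\]

\begin{definition}\label{def nonres}
We call $\Lambda$ \emph{non-resonant} if $X$ has a K\"ahler class $\eta$ such that $\alpha\cdot\eta^{d-p}=0$ for all $0<p<d$ and all $\alpha\in H^{2p}(X,\bQ)\cap H^{p,p}(X)$.
\end{definition}

The following elementary condition is sufficient (Proposition \ref{pro nonres}):
\begin{equation}\label{eq minors}
\parbox{0.8\textwidth}{\it the $d\times d$ minors of a complex $d\times2d$ matrix whose columns generate $\Lambda$ are linearly independent over $\bQ$.}
\end{equation}
It holds for every lattice if $d=1$ and for almost every lattice in general, and it is invariant under dilations. An explicit example is $\bZ^d\times M\bZ^d\subset\bR^{2d}$, where the entries of the matrix $M$ are square roots of $d^2$ distinct primes.

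Let $r=\frac1{12}\min_{\lambda\in\Lambda\setminus\{0\}}|\lambda|$ and $R=2r+\max_z\dist(z,\Lambda)$. Polynomials are always holomorphic polynomials.

\begin{definition}\label{def class}
For $K\geq1$, $\cD_K(\Lambda)$ is the set of Radon measures $a\geq0$ such that
\begin{equation}\label{eq class}
\int_{B(w+\lambda,r)}|p(z-\lambda)|^2\,da(z)\leq K^{1+|\lambda|}\int_{B(w,2r)}|p(z)|^2\,da(z)
\end{equation}
for all $w\in\bC^d$, $\lambda\in\Lambda$ and all polynomials $p$.
\end{definition}

\emph{Every} $\Lambda$-periodic Radon measure $a\geq0$ belongs to $\cD_1(\Lambda)$. Every doubling measure, in particular every $A_\infty$ weight, belongs to some $\cD_K(\Lambda)$ (Proposition \ref{pro doubling}). The union of these classes is stable under sums and under multiplication by weights with Lipschitz logarithm. Taking $p=1$ shows that its elements grow at most exponentially.

We call a set $Z\subset\bC^d$ \emph{negligible} if it is a union of at most $n$ cosets of $\Lambda$. To remove it from an integral we use the Carath\'eodory function
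\[
\rho_Z(z)=\sup\{|g(z)|:\ g\in\cO(B(z,6r)),\ |g|\leq1,\ g=0\text{ on }Z\cap B(z,6r)\}.
\]
For $d=1$ it equals $\prod_{\zeta\in Z}\min\{1,|z-\zeta|/6r\}$. In general it can be computed, up to constants, by linear algebra on polynomials of degree $n$ (Lemma \ref{lem kergin}). The substitute for the average of $a$ is
\begin{equation}\label{eq m}
m_a(w)=\inf_{Z\text{ negligible}}\int_{\overline B(w,R)}\rho_Z^2\,da .
\end{equation}

\begin{theorem}\label{teo up}
Let $\Lambda$ be non-resonant and $K\geq1$. There exists $C=C(\Lambda,K)>0$ such that, for all $a\in\cD_K(\Lambda)$ and $f\in L^2(\bR^d)$,
\[
\int_{\bC^d}m_a(z)|\langle f,\varphi_z\rangle|^2\,dz\leq C\int_{\bC^d}|\langle f,\varphi_z\rangle|^2\,da(z).
\]
\end{theorem}

The function $m_a$ describes the spectrum at every energy. Let $N_a(E)\in[0,\infty]$ be the rank of the spectral projection of $A_a$ on $[0,E)$, and let $|\cdot|$ denote Lebesgue measure.

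\begin{theorem}\label{teo spectrum}
Let $\Lambda$ be non-resonant with $\nu\notin\bZ$, and let $K\geq1$. There exists $C=C(\Lambda,K)>0$ such that, for all $a\in\cD_K(\Lambda)$ and $E>0$,
\begin{equation}\label{eq count}
C^{-1}|\{m_a<C^{-1}E\}|\leq N_a(E)\leq C|\{m_a<CE\}|.
\end{equation}
Moreover, with constants depending only on $\Lambda$ and $K$,
\begin{equation}\label{eq bottom}
\inf\sigma(A_a)\asymp\inf_w m_a(w),\qquad\inf\sigma_{\rm ess}(A_a)\asymp\liminf_{w\to\infty}m_a(w).
\end{equation}
Thus the spectrum of $A_a$ is discrete if and only if $m_a\to\infty$ at infinity.
\end{theorem}

\begin{remark}\
\begin{itemize}
\item[(a)] If $a$ is doubling then $m_a(w)\asymp a(B(w,1))$. Hence, for the Gaussian window, Theorem \ref{teo spectrum} contains \eqref{eq nicola}. Other values of $h$ reduce to ours by a dilation of the phase space, which preserves both doubling constants and non-resonance.
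\item[(b)] The constants are uniform over all periodic measures. For instance, if $1<\nu<2$ and $a=\sum_{\lambda}(\delta_\lambda+\delta_{\lambda+\zeta})$, then $\inf\sigma(A_a)\asymp\dist(\zeta,\Lambda)^2$ uniformly in $\zeta$.
\item[(c)] Let $\nu\notin\bZ$ and let $a$ be the characteristic function of $\Lambda+B(0,\varepsilon)$. As $\varepsilon\to0$ its averages over a period have order $\varepsilon^{2d}$, whereas \eqref{eq bottom} gives $\inf\sigma(A_a)\asymp\varepsilon^{2d+2k}$, with $k$ the least integer such that $\binom{k+d}{d}>\nu$. Indeed, $n$ points suffice to determine a polynomial of degree $<k$, but not one of degree $\leq k$.
\end{itemize}
\end{remark}

\subsection{Periodic zeros of entire functions and Gabor frames}
For $t>0$ let $\cF_t$ be the Fock space of entire functions on $\bC^d$ with finite norm $\|F\|^2=t^d\int|F|^2e^{-\pi t|z|^2}dz$. Given an entire function $F$, let $\cJ_z$ be the ideal of the local ring $\cO_z$ generated by the germs of the translates $F(\cdot-\lambda)$, $\lambda\in\Lambda$. The number of periodic zeros of $F$, with multiplicity, is
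\[
\ell(F)=\sum_{z\in\bC^d/\Lambda}\dim_\bC\cO_z/\cJ_z .
\]
The previous theorems rest on the following estimate.

\begin{theorem}\label{teo zeros}
If $\Lambda$ is non-resonant and $0\neq F\in\cF_t$, then $\ell(F)\leq t^d\nu$.
\end{theorem}

The bound is sharp: any union of fewer than $t^d\nu$ cosets lies in the zero set of some nonzero $F\in\cF_t$ (Lemma \ref{lem exist}). So no configuration of cosets, however special its position, does better than counting dimensions predicts.

\begin{corollary}\label{cor gabor}
Let $\Lambda$ be non-resonant and let $\Gamma$ be any union of $\ell\geq1$ distinct cosets of $\Lambda$. Then $\{\varphi_z\}_{z\in\Gamma}$ is a frame for $L^2(\bR^d)$ if and only if $\ell>\nu$, and a Riesz sequence if and only if $\ell<\nu$.
\end{corollary}

A hypothesis on $\Lambda$ cannot be avoided. If $d\geq2$ and $X$ contains a hypersurface, its theta function lies in some $\cF_t$ and vanishes on infinitely many cosets. All the above results then fail for large dilates of $\Lambda$. For $d=2$, non-resonance means exactly that $X$ contains no curve (Proposition \ref{pro nonres}). In that dimension it is therefore necessary and sufficient for the results to hold for all $h$.

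\subsection{Relation to sampling theory and complex geometry}
For $d=1$, Theorem \ref{teo zeros} follows from Jensen's formula, and Corollary \ref{cor gabor} is a case of the theorems of Lyubarskii, Seip and Wallst\'en \cite{lyubarskii,seip,sw}. Also for $d=1$, Ortega-Cerd\`a \cite{ortega} characterized the measures for which $A_a$ is bounded and invertible.

For $d\geq2$ the strict density inequalities remain necessary \cite{ghor}, but they are not sufficient. Lattices with special structure are treated in \cite{grochenig,gl,ruz}. The closest earlier result is due to Luef and Wang \cite{lw}. They showed that $\{\varphi_\lambda\}_{\lambda\in\Lambda}$ is a frame if $\nu<d!/d^d$ and the torus of the adjoint lattice has no proper subvariety of positive dimension; condition \eqref{eq minors} for $d=2$ appears there. They conjectured that $d!/d^d$ is the exact threshold, which is incompatible with the case $\ell=1$ of Corollary \ref{cor gabor}. For the spectral problem a single coset is not enough. We need all configurations and all multiplicities on one fixed lattice, because they occur as limits of singular symbols.

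To prove Theorem \ref{teo zeros} we resolve the span of the translates of $F$ by relations, relations among relations, and so on, allowing only coefficients of very small type. All the terms are infinite dimensional. An estimate for anti-Wick operators with operator-valued symbols shows that the resulting complex is nevertheless Fredholm (Proposition \ref{pro fredholm}). Its homology is thus made of coherent sheaves on $X$, and on a non-resonant torus these carry no obstruction.

Several ingredients are borrowed. The use of the Bando-Siu theorem to describe sheaves on general tori is Voisin's \cite{voisin}, and the von Neumann dimension is used as in Atiyah \cite{atiyah}. Iterated kernels of multiplication maps, and twists by non-integral classes, are familiar on abelian varieties \cite{pareschi,jp}. The compactness argument of Section \ref{sec up} follows Beurling's method of weak limits, and $m_a$ plays the part of Shen's auxiliary function \cite{shen}.

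\subsection{Further developments}
Our results concern the Gaussian window, and they do not cover arbitrary nonperiodic measures, for which zero sets of entire functions would have to count as negligible. The constant in Theorem \ref{teo up} is not effective, and it would be useful to bound it under a Diophantine form of \eqref{eq minors}. For $d\geq3$ we do not know whether the absence of proper subvarieties of positive dimension in $X$ suffices for Theorem \ref{teo zeros}.

\section{Preliminary results}

\subsection{Non-resonant lattices}

\begin{proposition}\label{pro nonres}
Condition \eqref{eq minors} implies that $\Lambda$ is non-resonant. If $\Lambda$ is non-resonant, every proper analytic subset of $X$ is finite. The converse of the last statement holds if $d=2$.
\end{proposition}
\begin{proof}
We identify cohomology classes with constant forms. The minors in \eqref{eq minors} are the coefficients of $\Omega=dz_1\wedge\dots\wedge dz_d$ in lattice coordinates. So \eqref{eq minors} says that $\gamma\wedge\Omega\neq0$ for every rational $d$-form $\gamma\neq0$, or equivalently that $\Omega(\xi)\neq0$ for every rational $d$-vector $\xi\neq0$.

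Suppose that $\alpha\neq0$ is a rational $(p,p)$-form with $0<p<d$. If $2p\leq d$, choose a rational form $\beta$ such that $\alpha\wedge\beta$ is a nonzero $d$-form. Since $\alpha\wedge\Omega=0$, this contradicts \eqref{eq minors}. If $2p>d$, the multivector $\xi$ dual to $\alpha$ is rational of type $(d-p,d-p)$, so its contraction with $\Omega$ vanishes. Choosing a rational $\xi'$ such that $\xi\wedge\xi'$ is a nonzero $d$-vector, we again contradict \eqref{eq minors}. This proves the first statement.

The class $\alpha$ of an irreducible analytic subset of codimension $p$ is rational, of type $(p,p)$, and satisfies $\alpha\cdot\eta^{d-p}>0$. This proves the second statement.

Let $d=2$ and suppose that $X$ has no curves. A nonzero integral $(1,1)$-class $c$ with $c^2\geq0$ would be semidefinite, and $c$ or $-c$ would be the class of the divisor of a theta function \cite[Chapter 3]{bl}. So the rational $(1,1)$-classes span a negative definite subspace of $H^{1,1}(X,\bR)$, which has signature $(1,3)$. Its orthogonal complement contains a class $\eta$ with $\eta^2>0$, and one of $\pm\eta$ is K\"ahler.
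\end{proof}

\subsection{Fock spaces and the trace per period}
The Bargmann transform $f\mapsto F$ is unitary from $L^2(\bR^d)$ onto $\cF_1$, and
\[
|\langle f,\varphi_z\rangle|=|F|_*(z):=|F(z)|e^{-\pi|z|^2/2}.
\]
We will also need vector-valued Fock spaces. For $t\in\bR$, a \emph{$t$-module} is a separable Hilbert space $H$ with unitary operators $U_\lambda$, $\lambda\in\Lambda$, such that
\[
U_\lambda U_{\lambda'}=e^{-i\pi t\,{\rm Im}(\lambda\cdot\overline{\lambda'})}U_{\lambda+\lambda'}.
\]
We regard $\bC^\ell$ as a $0$-module with $U_\lambda=1$. For $s\in\bR$ and an $H$-valued function $u$, put
\[
(W^s_\lambda u)(z)=e^{\pi sz\cdot\bar\lambda-\pi s|\lambda|^2/2}\,U_\lambda u(z-\lambda).
\]
If $\mu$ is a periodic measure, these operators make $L^2(e^{-\pi s|z|^2}d\mu;H)$ an $(s+t)$-module. For $s>0$ and $d\mu=s^ddz$ we call this space $L_s(H)$. Its subspace of entire functions is $\cF_s(H)=\cF_s\otimes H$.

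Let $k^s_z(y)=e^{\pi sy\cdot\bar z-\pi s|z|^2/2}$ be the normalized reproducing kernel. The isometry $\iota_z:H\to\cF_s(H)$, $\iota_zv=k_z^s\otimes v$, has adjoint $\iota_z^*u=e^{-\pi s|z|^2/2}u(z)$. For a bounded operator-valued function $b$, the anti-Wick operator $\Op_s(b)$ is the compression to $\cF_s(H)$ of the multiplication by $b$ on $L_s(H)$.

Let $\Delta$ be a half-open fundamental parallelepiped of $\Lambda$. If $A\geq0$ acts on one of the above $L^2$ spaces and commutes with the $W^s_\lambda$, set $\tau(A)=\tr(1_\Delta A1_\Delta)$. Operators on closed invariant subspaces are extended by zero. If $B$ is a bounded operator intertwining the actions on two such spaces, then
\[
\tau(B^*B)=\sum_\lambda\|1_{\Delta+\lambda}B1_\Delta\|_{\rm HS}^2=\sum_\lambda\|1_\Delta B1_{\Delta-\lambda}\|^2_{\rm HS}=\tau(BB^*).
\]
We write $\dim_\Lambda$ for the trace of the projection onto a closed invariant subspace. The last identity and the polar decomposition give the following facts.
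\begin{itemize}
\item[(T1)] The spectral projections of $B^*B$ and $BB^*$ on a Borel subset of $(0,\infty)$ have the same trace. In particular $\dim_\Lambda(\ker B)^\perp=\dim_\Lambda\overline{\ran B}$.
\item[(T2)] $\tau(\Pi A\Pi)=\tau(A^{1/2}\Pi A^{1/2})\leq\tau(A)$ for every invariant orthogonal projection $\Pi$.
\end{itemize}

\begin{lemma}\label{lem trace}
Let $\Pi$ be an invariant orthogonal projection in $\cF_s(H)$ and $\widetilde\Pi(z)=\iota_z^*\Pi\iota_z$. Then $\tau(\Pi)=s^d\int_\Delta\tr\widetilde\Pi(z)\,dz$; in particular $\dim_\Lambda\cF_s=s^d\nu$. If $\tau(\Pi)<\infty$, then $\widetilde\Pi(z)$ is of trace class for every $z$, and $\tau(\Op_{s'}(\widetilde\Pi))<\infty$ for every $s'>0$.
\end{lemma}
\begin{proof}
If $(u_i)$ is an orthonormal basis of $\ran\Pi$, then $\tr\widetilde\Pi(z)=\sum_i|u_i(z)|^2e^{-\pi s|z|^2}$, which gives the formula. Since $\widetilde\Pi(z)=U_\lambda\widetilde\Pi(z-\lambda)U_\lambda^*$, this function is periodic. By the submean inequality it is finite everywhere if it is integrable on $\Delta$. Finally, let $P$ be the projection onto $\cF_{s'}(H)$ and $B=P\widetilde\Pi^{1/2}$. Then $\Op_{s'}(\widetilde\Pi)=BB^*$ and $\tau(B^*B)=\|B1_\Delta\|^2_{\rm HS}=s'^d\int_\Delta\tr\widetilde\Pi(z)\,dz$.
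\end{proof}

\begin{lemma}\label{lem exist}
If $Z$ is a union of $\ell<t^d\nu$ cosets of $\Lambda$, some nonzero $F\in\cF_t$ vanishes on $Z$.
\end{lemma}
\begin{proof}
Let $\mu$ be the counting measure of $Z$. Restriction is a bounded intertwining operator from $\cF_t$ to $L^2(e^{-\pi t|z|^2}d\mu)$, and the latter space has $\dim_\Lambda=\ell$. By (T1) this operator is not injective.
\end{proof}

\subsection{The functions $\rho_Z$ and $m_a$}
The function $\rho_Z$ is periodic, and upper semicontinuous by Montel's theorem. The function $m_a$ is upper semicontinuous as well, because the ball in \eqref{eq m} is closed. A negligible set has at most $n$ points in any open ball of radius $6r$.

\begin{lemma}\label{lem kergin}
Let $Z$ be negligible and $y\in\bC^d$. Let $(p_i)$ be an orthonormal basis, for the norm of $L^2(B(y,1))$, of the polynomials of degree $\leq n$ that vanish on $Z'=Z\cap B(y,3r)$. Then $\rho_Z^2\asymp\sum_i|p_i|^2$ on $B(y,2r)$, with constants depending only on $\Lambda$.
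\end{lemma}
\begin{proof}
Fix $z\in B(y,2r)$. The sum $\sum_i|p_i(z)|^2$ is the maximum of $|p(z)|^2$ over the unit ball of that space of polynomials.

Let $g$ compete in the definition of $\rho_Z(z)$, and list $Z'\cup\{z\}$ as $\zeta_0,\dots,\zeta_k$, with $k\leq n$. The Kergin polynomial \cite{kergin}
\[
p(\zeta)=\sum_{j=0}^k\int_{\Sigma_j}D^jg(s_0\zeta_0+\dots+s_j\zeta_j)[\zeta-\zeta_0,\dots,\zeta-\zeta_{j-1}]\,ds_1\cdots ds_j,
\]
where $\Sigma_j$ is the standard simplex, agrees with $g$ at these points. Its norm is bounded by Cauchy's estimates, since $B(y,4r)\subset B(z,6r)$. This gives the upper bound for $\rho_Z$.

For the lower bound, multiply $p_i$ by the affine functions $\zeta\mapsto(\zeta-\zeta')\cdot\overline{(z-\zeta')}$, where $\zeta'$ runs over $(Z\setminus Z')\cap B(z,6r)$. Each of them is at least $r^2$ at $z$.
\end{proof}

\begin{lemma}\label{lem moderate}
There are $C_0,\beta_0\geq1$, depending only on $\Lambda$ and $K$, such that
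\[
\int_{\overline B(w',R)}\rho_Z^2\,da\leq C_0e^{\beta_0|w-w'|}\int_{\overline B(w,R)}\rho_Z^2\,da
\]
for all $a\in\cD_K(\Lambda)$, negligible $Z$ and $w,w'\in\bC^d$. Hence $m_a(w')\leq C_0e^{\beta_0|w-w'|}m_a(w)$.
\end{lemma}
\begin{proof}
Cover $\overline B(w',R)$ by a bounded number of balls of radius $r$ centered in it. Each can be written as $B(y+\lambda,r)$ with $|y-w|\leq R-2r$ and $|\lambda|\leq|w-w'|+2R$. Apply \eqref{eq class} to the polynomials $p_i$ of Lemma \ref{lem kergin}, and use the periodicity of $\rho_Z$ and the inclusion $B(y,2r)\subset\overline B(w,R)$.
\end{proof}

\begin{proposition}\label{pro doubling}
A doubling measure $a$ belongs to $\cD_K(\Lambda)$ and satisfies $m_a(w)\asymp a(B(w,1))$. Here $K$ and the constants depend only on $\Lambda$ and on the doubling constant.
\end{proposition}
\begin{proof}
Let $B=B(w,2r)$. There are $c,\kappa>0$ such that $a(B(z,\varrho))\geq c\varrho^\kappa a(B)$ for $z\in B$ and $\varrho\leq2r$. Given $p\neq0$, let $z_0$ maximize $\dist(z,\partial B)^\kappa|p(z)|^2$ in $B$, and put $\varrho=\dist(z_0,\partial B)$. Then $|p|^2\leq2^\kappa|p(z_0)|^2$ on $B(z_0,\varrho/2)$. By Cauchy's estimates $|p|\geq|p(z_0)|/2$ on a ball $B(z_0,c'\varrho)$. Therefore
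\[
\int_B|p|^2da\geq c''\varrho^\kappa|p(z_0)|^2a(B)\geq c''r^\kappa a(B)\sup_{B(w,r)}|p|^2.
\]
Since $a(B(w+\lambda,r))\leq C(1+|\lambda|)^Ca(B)$, we obtain \eqref{eq class}.

For the last assertion, note that $\rho_Z\leq1$. Moreover $B(w,R)$ contains a ball of fixed radius at a fixed positive distance from $Z$, and on it $\rho_Z$ is bounded below, as products of affine functions show.
\end{proof}

\section{Proof of Theorem \ref{teo zeros}}\label{sec zeros}
Fix $0\neq F\in\cF_t$ and $\theta>t$. Non-resonance is not used until Section \ref{sec vanishing}.

\subsection{A Fredholm resolution}
Set $s_1=t$ and
\[
s_{j+2}=256^j\,d\,s_{j+1}\quad(1\leq j\leq2d),\qquad t_j=s_1+\dots+s_j,\qquad t_0=0,
\]
where $s_2>0$ is so small that $t_{2d+2}<\theta$. Let $H_0=\bC$ and let $H_1\subset\cF_t$ be the closed span of the functions $W^t_\lambda F$. Given a $t_j$-module $H_j\subset\cF_{s_j}(H_{j-1})$, let $e_j(z):H_j\to H_{j-1}$ be the evaluation at $z$, and define
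\[
H_{j+1}=\{u\in\cF_{s_{j+1}}(H_j):\ e_j(z)u(z)=0\text{ for all }z\},\qquad 1\leq j\leq 2d+1.
\]
For an $H_j$-valued function $u$ write $(e_ju)(z)=e_j(z)u(z)$. The definitions give
\begin{equation}\label{eq equiv}
e_jW^s_\lambda u=W_\lambda^{s+s_j}e_ju\qquad(s\in\bR,\ \lambda\in\Lambda).
\end{equation}
So $H_{j+1}$ is a closed invariant subspace, hence a $t_{j+1}$-module. The operators $e_j(z)$ depend holomorphically on $z$ and satisfy $e_j(z)e_{j+1}(z)=0$. We put $e_0=0$.

\begin{proposition}\label{pro fredholm}
For every $z\in\bC^d$ and $0\leq j\leq2d+1$, the range of $e_{j+1}(z)$ is closed and has finite codimension in $\ker e_j(z)$.
\end{proposition}
\begin{proof}
The case $j=0$ is trivial. Let $b_j(z)=e^{-\pi s_j|z|^2/2}e_j(z)$, which is the restriction of $\iota_z^*$ to $H_j$, and let $c_j=16^{1-j}$. We claim that for $1\leq j\leq 2d+1$ there is an invariant orthogonal projection $\Pi_j$ in $\cF_{s_{j+1}}(H_j)$ such that
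\begin{equation}\label{eq claim}
\tau(\Pi_j)<\infty,\qquad b_{j+1}(z)b_{j+1}(z)^*+b_j(z)^*b_j(z)\geq c_j-\widetilde\Pi_j(z)\quad\text{for all }z.
\end{equation}
By Lemma \ref{lem trace}, $\widetilde\Pi_j(z)$ is compact. So the Laplacian in \eqref{eq claim} has closed range and finite dimensional kernel, and the proposition follows from the Hodge decomposition of $H_j$.

For $j=1$ let $\Pi_1$ project onto $H_2^\perp$. Since $H_2$ is the kernel of a bounded intertwining operator with values in the scalar space $\cF_{s_1+s_2}$, (T1) gives $\tau(\Pi_1)<\infty$. Also $b_2b_2^*=1-\widetilde\Pi_1$.

Assume \eqref{eq claim} for some $j\leq2d$. Write
\[
\sigma=s_{j+1},\quad s=s_{j+2},\quad b=b_{j+1},\quad\delta=(d\sigma/s)^{1/2}=c_j/16,\quad\gamma=(1+\sigma/s)^{-d/2}.
\]
Then $2(1-\gamma)\leq\delta^2$ and $\gamma^{-2}\leq2$. Consider the intertwining operator
\[
D:\cF_s(H_{j+1})\to\cF_{s+\sigma}(H_j),\qquad Du=e_{j+1}u.
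\]
Its kernel is $H_{j+2}$, and computing $\|Du\|^2$ gives $D^*D=\gamma^{-2}\Op_s(b^*b)$.

\emph{Step 1.} We show that
\begin{equation}\label{eq DD}
\|DD^*-\Op_{s+\sigma}(bb^*)\|\leq2\delta.
\end{equation}
Let $M:\cF_s(\cF_\sigma(H_j))\to\cF_{s+\sigma}(H_j)$ be the restriction to the diagonal, $(Mu)(z)=u(z)(z)$. Its adjoint maps $k_z^{s+\sigma}\otimes v$ to $k^s_z\otimes k^\sigma_z\otimes v$, and is therefore an isometry. A second isometry $S:\cF_{s+\sigma}(H_j)\to L_s(\cF_\sigma(H_j))$ is given by
\[
(Sv)(z)=\gamma^{-1}e^{-\pi\sigma|z|^2/2}\,k_z^\sigma\otimes v(z).
\]
The reproducing property gives $\langle u,Sv\rangle=\gamma\langle Mu,v\rangle$ for $u\in\cF_s(\cF_\sigma(H_j))$. Taking $u=M^*v$ we find $\|M^*v-Sv\|^2=2(1-\gamma)\|v\|^2\leq\delta^2\|v\|^2$. If $P$ is the projection of $\cF_\sigma(H_j)$ onto $H_{j+1}$, then
\[
DD^*=M(1\otimes P)M^*,\qquad\Op_{s+\sigma}(bb^*)=S^*(1\otimes P)S,
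\]
and \eqref{eq DD} follows.

\emph{Step 2.} Let $\Pi$ and $\Pi_{j+1}$ be the spectral projections on $(0,c_j/4]$ of $DD^*$ and $D^*D$, respectively. A unit vector $v\in\ran\Pi$ lies in $\overline{\ran D}$, so $b_j(z)v(z)=0$ for all $z$. By \eqref{eq DD} and \eqref{eq claim},
\[
c_j/4\geq\langle DD^*v,v\rangle\geq c_j-2\delta-\langle\Op_{s+\sigma}(\widetilde\Pi_j)v,v\rangle.
\]
Hence $\Pi\leq(2/c_j)\,\Pi\Op_{s+\sigma}(\widetilde\Pi_j)\Pi$. By (T1), (T2) and Lemma \ref{lem trace}, $\tau(\Pi_{j+1})=\tau(\Pi)<\infty$.

\emph{Step 3.} Let $P'$ be the projection onto $\ker D=H_{j+2}$. By the spectral theorem,
\begin{equation}\label{eq spectral}
P'+2\Op_s(b^*b)\geq P'+D^*D\geq\tfrac{c_j}4(1-\Pi_{j+1}).
\end{equation}
We compress this inequality by $\iota_w$. We have $\iota_w^*P'\iota_w=b_{j+2}(w)b_{j+2}(w)^*$ and
\[
\iota_w^*\Op_s(b^*b)\iota_w=s^d\int b(z)^*b(z)\,e^{-\pi s|z-w|^2}dz.
\]
The operator $b(z)^*b(z)$ is the compression to $H_{j+1}$ of the projection onto $k_z^\sigma\otimes H_j$. Thus
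\[
\|b(z)^*b(z)-b(w)^*b(w)\|\leq(1-e^{-\pi\sigma|z-w|^2})^{1/2}\leq(\pi\sigma)^{1/2}|z-w|,
\]
and the last integral differs from $b(w)^*b(w)$ by at most $\delta$ in norm. So \eqref{eq spectral} gives
\[
2\big(b_{j+2}b_{j+2}^*+b^*b\big)(w)\geq\tfrac{c_j}4-2\delta-\widetilde\Pi_{j+1}(w)=2c_{j+1}-\widetilde\Pi_{j+1}(w),
\]
which implies \eqref{eq claim} for $j+1$.
\end{proof}

\subsection{Descent to the torus}
Let $\varpi:\bC^d\to X$ be the projection. For $0\leq j\leq 2d+2$ we define two sheaves of $\cO_X$-modules. Their sections over an open set $V\subset X$ are holomorphic maps $v:\varpi^{-1}(V)\to H_j$, subject to the following conditions.
\begin{itemize}
\item For $\cE_j$: $W^{-t_j}_\lambda v=v$ for all $\lambda$. The operators $W_\lambda^{-t_j}$ form a true action of $\Lambda$.
\item For $\cC_j$: $\int_{\varpi^{-1}(V')}|v|^2e^{-\pi(\theta-t_j)|z|^2}dz<\infty$ for every compact $V'\subset V$.
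\end{itemize}
The maps $e_j$ make $\cE_\bullet$ and $\cC_\bullet$ into complexes, by \eqref{eq equiv} and the bound $\|b_j\|\leq1$. We have $\cE_0=\cO_X$, and we write $\cV=\cC_0$, so that $H^0(X,\cV)=\cF_\theta$.

The image of $\cE_1\to\cO_X$ is the ideal sheaf $\cJ$ with stalks $\cJ_z$. Indeed it contains the translates of $F$. Conversely, its elements are locally uniform limits of elements of $\cJ_z$, and ideals of $\cO_z$ are closed under such limits.

Over a small ball of $X$, lifted to $\bC^d$, restriction identifies $\cE_j$ with the sheaf $\cO(H_j)$ of $H_j$-valued holomorphic functions. Similarly $v\mapsto(W^{\theta-t_j}_\lambda v)_{\lambda\in\Lambda}$ identifies $\cC_j$ with $\cO(\ell^2(\Lambda)\otimes H_j)$. By \eqref{eq equiv}, the differential of $\cC_\bullet$ becomes $1\otimes e_j(z)$.

In particular $\cV$ is locally $\cO(\ell^2)$, which is flat over $\cO$. We recall why. An exact sequence of finite free sheaves gives, on small polydiscs $U$, an exact sequence of nuclear Fr\'echet spaces with closed ranges. It stays exact after the completed tensor product with $\ell^2$, and $\cO(U)\widehat\otimes\ell^2=\cO(U;\ell^2)$; see \cite{ep}.

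\begin{lemma}\label{lem coherent}
For $0\leq j\leq2d$, the $j$-th homology sheaf $\cH_j$ of $\cE_\bullet$ is coherent, and the $j$-th homology sheaf of $\cC_\bullet$ is $\cH_j\otimes\cV$.
\end{lemma}
\begin{proof}
We use the standard finite dimensional reduction of a Fredholm complex (cf. \cite{ep}). Fix $z_0$ and split $H_j=B_j\oplus G_j\oplus C_j$ orthogonally, with $B_j=\ran e_{j+1}(z_0)$, $B_{2d+2}=0$ and $C_j=(\ker e_j(z_0))^\perp$. By Proposition \ref{pro fredholm}, $\dim G_j<\infty$ for $j\leq2d+1$, and the block $C_j\to B_{j-1}$ of $e_j(z)$ is invertible near $z_0$.

Holomorphic row and column operations, equal to the identity at $z_0$, remove the other blocks in its row and column. Since consecutive differentials compose to zero, the isomorphism $C_j\to B_{j-1}$ then splits off as a direct summand of the complex. Doing this for each $j$, we write the complex near $z_0$ as the sum of a contractible complex and a holomorphic complex with terms $G_j$. This proves that $\cH_j$ is coherent for $j\leq2d$.

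Multiplication defines a global morphism of complexes $\cE_\bullet\otimes\cV\to\cC_\bullet$. It respects the local splitting and is an isomorphism on the summands $G_j$, $j\leq2d+1$. So it induces an isomorphism on homology in degrees $\leq2d$. We conclude by the flatness of $\cV$.
\end{proof}

\subsection{Vanishing of cohomology}\label{sec vanishing}
Let $\mathcal S$ be $\cC_j$, or $\cG\otimes\cV$ with $\cG$ a Hermitian holomorphic vector bundle on $X$. In both cases $\mathcal S$ consists of weighted square integrable holomorphic sections on the covering. It is resolved by the sheaves of $(0,q)$-forms $u$ such that $u$ and $\bar\partial u$ satisfy the same integrability condition. These sheaves are fine. Locally they consist of forms with values in a fixed Hilbert space, so exactness follows from H\"ormander's estimate on a ball, applied to each coordinate.

Since $X$ is compact, $H^q(X,\mathcal S)$ is thus the weighted $L^2$ Dolbeault cohomology on $\bC^d$. H\"ormander's theorem for the weight $\pi(\theta-t_j)|z|^2$ (see \cite[Chapter VIII]{demailly}), again applied to each coordinate, gives
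\begin{equation}\label{eq acyclic}
H^q(X,\cC_j)=0\qquad(q\geq1).
\end{equation}

We use two theorems on a reflexive sheaf $\cG$ that is slope stable with respect to a K\"ahler class $\eta$. If $d=2$, then $\cG$ is locally free and has a Hermite-Einstein metric \cite{uy}. If $d\geq3$, $c_1(\cG)=0$ in $H^2(X,\bQ)$ and $c_2(\cG)\cdot\eta^{d-2}=0$, then $\cG$ is locally free and has a flat Hermitian metric \cite{bs}; see also \cite[Appendix]{voisin}.

\begin{proposition}\label{pro vanishing}
If $\Lambda$ is non-resonant, then $H^q(X,\cG\otimes\cV)=0$ for all $q\geq2$ and every coherent sheaf $\cG$ on $X$.
\end{proposition}
\begin{proof}
Since $\cV$ is flat, the property is stable under extensions. Torsion sheaves have finite support by Proposition \ref{pro nonres}, so for them the cohomology vanishes for all $q\geq1$. By induction on the rank we may assume that $\cG$ is torsion free and has no nonzero subsheaf of smaller rank. As $\cG^{**}/\cG$ is torsion, we may also replace $\cG$ by $\cG^{**}$. Now $\cG$ is reflexive, and stable for the class $\eta$ of Definition \ref{def nonres}, which we represent by a constant form.

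If $d=1$, then $\cG$ is locally free and there are no $(0,q)$-forms with $q\geq2$.

Let $d\geq3$. The Chern classes of $\cG$ are rational Hodge classes, so
\[
c_1\cdot\eta^{d-1}=c_1^2\cdot\eta^{d-2}=c_2\cdot\eta^{d-2}=0 .
\]
The Hodge index theorem gives $c_1=0$. Hence $\cG$ is flat, $\varpi^*\cG$ is a trivial Hermitian bundle, and H\"ormander's theorem applies as in \eqref{eq acyclic}.

Let $d=2$, so that only $q=2$ matters. Since $c_1\cdot\eta=0$, the Hermite-Einstein metric of $\cG$ has mean curvature zero. After multiplication by $e^{-\pi\theta|z|^2}$, its lift to $\varpi^*\cG$ has mean curvature equal to a positive multiple of the identity. We identify $(0,2)$-forms with $(2,2)$-forms. On these, the curvature term in the Bochner-Kodaira-Nakano identity is the mean curvature. The $L^2$ existence theorem on the complete K\"ahler manifold $(\bC^2,\eta)$ \cite[Chapter VIII, \S4]{demailly} shows that every square integrable $(0,2)$-form is $\bar\partial$ of a square integrable form.
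\end{proof}

\subsection{Conclusion}
Let $\cB_j\subset\cZ_j\subset\cC_j$ be the sheaves of boundaries and cycles. By Lemma \ref{lem coherent}, for $1\leq j\leq2d$ there are exact sequences
\[
0\to\cZ_j\to\cC_j\to\cB_{j-1}\to0,\qquad0\to\cB_j\to\cZ_j\to\cH_j\otimes\cV\to0 .
\]
By \eqref{eq acyclic}, $H^j(X,\cB_{j-1})\cong H^{j+1}(X,\cZ_j)$. By Proposition \ref{pro vanishing}, the latter group is a quotient of $H^{j+1}(X,\cB_j)$. Now $H^{2d+1}(X,\cB_{2d})=0$, because $X$ has real dimension $2d$. Descending induction on $j$ gives $H^1(X,\cB_0)=0$.

Since $\cV/\cB_0=(\cO_X/\cJ)\otimes\cV$, the map $\cF_\theta\to H^0(X,(\cO_X/\cJ)\otimes\cV)$ is onto. The support of $\cO_X/\cJ$ is a proper analytic subset of $X$, hence finite. So $\ell=\ell(F)<\infty$. Let $\chi:\cF_\theta\to\bigoplus_{z\in\Delta}\cO_z/\cJ_z\cong\bC^\ell$ be the natural map. In the local trivializations of $\cV$, the surjectivity just proved says that
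\begin{equation}\label{eq onto}
\cF_\theta\to\ell^2(\Lambda;\bC^\ell),\qquad G\mapsto\big(\chi(W^\theta_{-\lambda}G)\big)_{\lambda\in\Lambda},\qquad\text{is onto.}
\end{equation}
This operator is bounded by Cauchy's estimates. After multiplying its $\lambda$-th component by $e^{\pi\theta|\lambda|^2/2}$, it intertwines the actions $W^\theta$ on $\cF_\theta$ and on $L^2(e^{-\pi\theta|z|^2}d\mu;\bC^\ell)$, where $\mu$ is the counting measure of $\Lambda$. By (T1), $\ell\leq\dim_\Lambda\cF_\theta=\theta^d\nu$. Letting $\theta\downarrow t$ proves Theorem \ref{teo zeros}. \qed

\section{Proof of Theorem \ref{teo up}}\label{sec up}
The first lemma produces negligible sets from approximations of a function with few periodic zeros.

\begin{lemma}\label{lem points}
Let $F_k\to F$ be entire functions converging locally uniformly, with $\ell(F)\leq n$, and let $\varepsilon_k>0$. There are a finite set $\Lambda_0\subset\Lambda$, a constant $C$ and negligible sets $Z_k$ such that, for large $k$,
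\begin{equation}\label{eq points}
\rho_{Z_k}(z)\leq C\psi_k(z)\quad\text{on }\overline B(0,R),\qquad\psi_k(z):=\varepsilon_k+\sum_{\lambda\in\Lambda_0}|F_k(z-\lambda)|.
\end{equation}
\end{lemma}
\begin{proof}
Fix $x\in\bC^d$ and let $n_x=\dim\cO_x/\cJ_x\leq n$. Then $(z-x)^\alpha\in\cJ_x$ for $|\alpha|=n$. Write the space of polynomials of degree $\leq n$ as $V\oplus V'$, where $V'$ consists of those in $\cJ_x$; thus $\dim V=n_x$.

Choose a finite set $\Lambda_0$ and a polydisc $P$ centered at $x$, of diameter $<6r$, such that every element of $V'$ is a combination of the $F(\cdot-\lambda)$, $\lambda\in\Lambda_0$, with coefficients holomorphic near $\overline P$. Every element of the Hardy space $H^2(P)$ is a polynomial of degree $<n$ plus a sum $\sum_{|\alpha|=n}(z-x)^\alpha u_\alpha$ with $u_\alpha\in H^2(P)$. Therefore the operator
\[
V\oplus H^2(P)^{\Lambda_0}\to H^2(P),\qquad(v,(g_\lambda))\mapsto v+\sum_{\lambda\in\Lambda_0}g_\lambda F(\cdot-\lambda),
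\]
is onto. For large $k$ it remains onto, with uniformly bounded right inverses, when $F$ is replaced by $F_k$. Let $P_x$ be the closed concentric polydisc of half the size. It follows that for every $g\in H^2(P)$ there is $v\in V$ with
\begin{equation}\label{eq approx}
|g-v|\leq C\|g\|_{H^2}\,\psi_k\qquad\text{on }P_x .
\end{equation}

Let $(v_i)$ be a basis of $V$. Choose $\zeta_1,\dots,\zeta_{n_x}\in P_x$, depending on $k$, that maximize $|\det(v_i(\zeta_j)/\psi_k(\zeta_j))|$. By Cramer's rule, $|v|/\psi_k\leq\sum_j|v(\zeta_j)|/\psi_k(\zeta_j)$ on $P_x$ for every $v\in V$. If $g$ vanishes at the points $\zeta_j$, then \eqref{eq approx} bounds each term of this sum by $C\|g\|_{H^2}$, and so
\[
|g|\leq C(n_x+1)\|g\|_{H^2}\,\psi_k\qquad\text{on }P_x .
\]
For $z\in P_x$ we have $P\subset B(z,6r)$. Hence $\rho_Z\leq C(n_x+1)\psi_k$ on $P_x$ whenever $Z$ contains the points $\zeta_j$.

Finitely many polydiscs $P_x$, with centers distinct modulo $\Lambda$, cover $X$. Let $Z_k$ be the union of the cosets of all the points selected in them. It is negligible because $\sum n_x\leq n$. Since $\rho_{Z_k}$ is periodic, \eqref{eq points} holds after enlarging $\Lambda_0$.
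\end{proof}

\begin{lemma}\label{lem local}
Let $\Lambda$ be non-resonant, $K\geq1$ and $\beta,\varepsilon>0$. There is $C>0$ such that, for all $a\in\cD_K(\Lambda)$, $F\in\cF_1$ and $w\in\bC^d$,
\begin{equation}\label{eq local}
m_a(w)|F|_*^2(w)\leq C\int|F|_*^2\,e^{-\beta|z-w|}da(z)+\varepsilon\,m_a(w)\int|F|_*^2\,e^{-\beta|z-w|}dz .
\end{equation}
\end{lemma}
\begin{proof}
The class $\cD_K(\Lambda)$, the family of negligible sets and the family of functions $|F|_*$ are invariant under all translations. So we may take $w=0$. If the statement fails, by homogeneity there are $a_k\in\cD_K(\Lambda)$ and $F_k\in\cF_1$ with $m_{a_k}(0)=1$, $F_k(0)=1$ and
\begin{equation}\label{eq contra}
\int|F_k|_*^2\,e^{-\beta|z|}da_k\leq1/k,\qquad\int|F_k|_*^2\,e^{-\beta|z|}dz\leq1/\varepsilon .
\end{equation}
By the second bound, a subsequence of $F_k$ converges locally uniformly to a function $F$ with $F(0)=1$ that lies in $\cF_t$ for every $t>1$. Theorem \ref{teo zeros} gives $\ell(F)\leq\nu$, hence $\ell(F)\leq n$.

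By the first bound, $\int_B|F_k|^2da_k\to0$ for every ball $B$. Inequality \eqref{eq class} extends to entire functions by approximation. Therefore $\int_B|F_k(z-\lambda)|^2da_k(z)\to0$ for every ball $B$ and every $\lambda\in\Lambda$. Choose $\varepsilon_k>0$ with $\varepsilon_k^2\,a_k(\overline B(0,R))\to0$. Lemma \ref{lem points} then gives
\[
1=m_{a_k}(0)\leq C^2\int_{\overline B(0,R)}\psi_k^2\,da_k\to0,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo up}]
For $T>0$ let $m=\min\{m_a,T\}$. Multiplying \eqref{eq local} by $m(w)/m_a(w)\leq1$, when $m_a(w)>0$, shows that it holds with $m$ in place of $m_a$. By Lemma \ref{lem moderate}, $m(w)\leq C_0e^{\beta_0|z-w|}m(z)$. Take $\beta=\beta_0+1$ and integrate in $w$. We get
\[
\int m|F|_*^2\,dz\leq C\int|F|^2_*\,da+\varepsilon C_1\int m|F|_*^2\,dz,\qquad C_1=C_0\int e^{-|w|}dw .
\]
The last term is finite, and for $\varepsilon=1/(2C_1)$ it is absorbed by the left-hand side. Let $T\to\infty$.
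\end{proof}

\section{The spectrum of anti-Wick operators}

\subsection{Eigenvalues and the bottom of the spectrum}
\begin{proof}[Proof of Theorem \ref{teo spectrum}]
Constants depend only on $\Lambda$ and $K$. By the variational principle, $N_a(E)$ is the supremum of the dimensions of the subspaces of $\cF_1$ on which $\int|F|_*^2\,da<E\|F\|^2$ for $F\neq0$.

Let $F_1,\dots,F_N$ be orthonormal in such a subspace. By Theorem \ref{teo up}, at least half of the mass of each $|F_i|_*^2$ lies in $\{m_a<2CE\}$. Since $\sum_i|F_i|_*^2\leq1$ by Bessel's inequality, $N\leq2|\{m_a<2CE\}|$. This is the upper bound in \eqref{eq count}.

For the lower bound we build test functions. Since $n<\nu$, we can fix $0<t<1$ with $n<t^d\nu$. Let $Z$ be negligible and $w\in\bC^d$. By Lemma \ref{lem exist} some nonzero $F\in\cF_t$ vanishes on $Z$. The function $|F|e^{-\pi t|z|^2/2}$ tends to $0$ at infinity. Replacing $F$ by a multiple of some $W^t_\lambda F$, we may assume that its maximum equals $1$ and is attained at a point $z_0\in\overline B(w,R)$. Then $G=Fk^{1-t}_{z_0}$ vanishes on $Z$ and satisfies
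\[
|G|_*(z)\leq e^{-\pi(1-t)|z-z_0|^2/2},\qquad\|G\|_{\cF_1}\geq|G|_*(z_0)=1 .
\]
For fixed $z$, the holomorphic function $y\mapsto G(y)/k^1_z(y)$ vanishes on $Z$ and has modulus $|G|_*(y)e^{\pi|y-z|^2/2}$. By the definition of $\rho_Z$, there is $\kappa>0$ such that
\begin{equation}\label{eq test}
|G|_*(z)\leq C\rho_Z(z)e^{-\kappa|z-w|^2}.
\end{equation}

Let $w_1,\dots,w_N$ be points of $\{m_a<E'\}$ at mutual distance at least $L$. Choose negligible sets $Z_i$ with $\int_{\overline B(w_i,R)}\rho_{Z_i}^2da<E'$, and let $G_i$ be the function associated with $Z_i$ and $w_i$. By \eqref{eq test} and Schur's test, $\|\sum c_iG_i\|^2\geq\frac12\sum|c_i|^2$ once $L$ is a large enough constant. By \eqref{eq test}, the Cauchy-Schwarz inequality and Lemma \ref{lem moderate},
\[
\int\Big|\sum_ic_iG_i\Big|_*^2da\leq C\sum_i|c_i|^2\int\rho_{Z_i}^2e^{-\kappa|z-w_i|^2}da\leq C'E'\sum_i|c_i|^2 .
\]
Hence $N_a(3C'E')\geq N$. A maximal $L$-separated subset of $\{m_a<E'\}$ has at least $|\{m_a<E'\}|/|B(0,L)|$ points. This completes the proof of \eqref{eq count}.

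Finally, $\inf\sigma(A_a)=\inf\{E:N_a(E)>0\}$ and $\inf\sigma_{\rm ess}(A_a)=\inf\{E:N_a(E)=\infty\}$. By Lemma \ref{lem moderate}, $m_a(w)<E$ implies $m_a<CE$ on $B(w,1)$. So \eqref{eq bottom} follows from \eqref{eq count}.
\end{proof}

\subsection{Discrete periodic symbols}
\begin{proof}[Proof of Corollary \ref{cor gabor}]
The set $\Gamma$ is separated and has density $\ell/\nu$, so the upper frame and Riesz bounds hold. By \cite{ghor}, a sampling set for $\cF_1$ has lower density $>1$ and an interpolating set has upper density $<1$. This gives the necessity of both conditions.

Suppose $\ell>\nu$, and let $a\in\cD_1(\Lambda)$ be the counting measure of $\Gamma$. A negligible set $Z$ has at most $n<\ell$ cosets. So some coset in $\Gamma$ has distance from $Z$ at least half the separation constant of $\Gamma$. On that coset $\rho_Z\geq c>0$, with $c$ independent of $Z$, and every ball $\overline B(w,R)$ meets it. Thus $m_a\geq c^2$, and Theorem \ref{teo up} is the lower frame inequality.

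Suppose $\ell<\nu$. By Lemma \ref{lem exist} there are $t<1$ and $0\neq F\in\cF_t$ vanishing on $\Gamma$. For $z\in\Gamma$, evaluation at $z$ factors through $\cO_z/\cJ_z$. So \eqref{eq onto} with $\theta=1$ shows that $G\mapsto(G(z)e^{-\pi|z|^2/2})_{z\in\Gamma}$ maps $\cF_1$ onto $\ell^2(\Gamma)$. Its adjoint is then bounded below, which is the lower Riesz inequality.
\end{proof}

\end{document}
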